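\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dto}{\xrightarrow{\ \mathrm d\ }}

\title{Outlier fluctuations and the edge of the non-backtracking spectrum of sparse random graphs}
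\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the non-backtracking matrix of a random graph with $n$ vertices and bounded mean degree. Our class of graphs contains the Erd\H{o}s--R\'enyi graph, the stochastic block model, and their weighted and oriented versions. We find the limiting fluctuations of all outlying eigenvalues. A simple outlier is Gaussian on the scale $n^{-1/2}$, and a Jordan block of size $\kappa$ in the mean matrix leads to the scale $n^{-1/(2\kappa)}$. Once the outliers are subtracted, the trace of the $k$-th power satisfies a central limit theorem for $k$ as large as a small power of $n$. It follows that, for some $c>0$, the next $n^c$ eigenvalues lie within $n^{-c}$ of the Kesten--Stigum circle. This gives polynomial precision both in the upper bound of Bordenave, Lelarge and Massouli\'e and in the lower bound that they conjectured.
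\end{abstract}

\section{Introduction}\label{sec:intro}

The non-backtracking matrix is one of the main spectral tools for sparse networks, see \cite{Krz,BLM,SM,BCN} and references therein. When the mean degree is bounded, the extreme eigenvalues of the adjacency matrix are governed by a few vertices of high degree. Those of the non-backtracking matrix still reflect the global structure of the graph, and they detect communities down to the Kesten--Stigum threshold.

The first order picture was predicted in \cite{Krz} and proved by Bordenave, Lelarge and Massouli\'e \cite{BLM}. Locally the graph is a multi-type branching process, with some growth rate $\rho$. Each eigenvalue $\mu$ of its mean matrix with $|\mu|^2>\rho$ produces an outlier $\mu+o(1)$, and all other eigenvalues have modulus at most $\sqrt\rho+o(1)$. This leaves two second order questions: how do the outliers fluctuate, and where exactly does the rest of the spectrum end? We answer the first completely, and the second up to a polynomially small error. The results go beyond the literature known to us in the following ways.

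\begin{itemize}
\item We obtain the joint limit law of the outliers at bounded mean degree. Gaussian fluctuations of outliers of the adjacency matrix are known when the mean degree diverges fast enough \cite{FK,EKYY,CCH}. At bounded degree, \cite{BLM,SM,BCN} bound the distance from an outlier to its limit, but identify neither its order nor its law.

\item We locate the edge of the remaining spectrum from both sides with error $n^{-c}$. The upper bounds of \cite{BLM,SM} use powers of the matrix of order $\log n$, and their error is at least of order $1/\log n$. The matching lower bound was conjectured in \cite{BLM} for the Erd\H{o}s--R\'enyi graph. We recall that its qualitative form, with error $o(1)$, has recently been announced by McKenzie \cite{McK}, and we claim no priority for that statement. Polynomial precision is known for random regular graphs \cite{HY,HMY}, where the problem reduces to one about a symmetric matrix. That reduction is not available here.

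\item We do not require the mean matrix to be symmetric or diagonalisable. It may have complex eigenvalues, Jordan blocks, and eigenvalues exactly at the threshold.
\end{itemize}

Let us first describe the results in the simplest case. An \emph{arc} is an ordered pair $(i,j)$ of distinct elements of $[n]=\{1,\dots,n\}$. Given weights $y=(y_{ij})$ on the arcs, the non-backtracking matrix $B_y$ is indexed by arcs and has entries
\[
 B_y\big((i,j),(k,l)\big)=\mathbf 1_{\{j=k,\ l\neq i\}}\,y_{kl}.
\]
Let $w$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph with edge probability $d/n$, where $d>1$ is fixed. Put $B=B_w$, and list its eigenvalues so that $|\lambda_1|\ge|\lambda_2|\ge\cdots$. Arcs that are absent from the graph only add zero eigenvalues. We write w.h.p.\ for ``with probability tending to one as $n\to\infty$''.

\begin{theorem*}[Outliers (simplified)]
As $n\to\infty$,
\[
 \sqrt n\,(\lambda_1-d)\dto \mathcal N\Big(0,\frac{2d^2}{d-1}\Big).
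\]
\end{theorem*}

\begin{theorem*}[Traces (simplified)]
There is $c>0$ such that, if $k=k_n\to\infty$ and $k\le n^c$, then
\[
 \frac{\tr B^k-\lambda_1^k}{\sqrt{2k\,d^k}}\dto\mathcal N(0,1).
\]
\end{theorem*}

\begin{theorem*}[Edge (simplified)]
There is $c>0$ such that w.h.p.\ $\big||\lambda_j|-\sqrt d\,\big|\le n^{-c}$ for all $2\le j\le n^c$.
\end{theorem*}

These results parallel the fluctuation theory of Dean and Horton \cite{DH} for non-local branching Markov processes, which extends the finite-type theory of \cite{KS,Jan04}. They single out the finitely many modes of the mean semigroup that grow faster than the square root of the population. These \emph{large} modes are subtracted together with their Jordan structure and their random amplitudes. What remains has square root size and is Gaussian.

A similar pattern appears in the sequence $\tr B^k$. Here it is the growth rates of the large modes that are random: they are the outliers. Their fluctuations are given by a series that converges under the same condition as the martingales of \cite{DH}. The Gaussian remainder has size $\sqrt{k\rho^k}$. Since this remainder is also the sum of the $k$-th powers of all the other eigenvalues, some of them must have modulus close to $\sqrt\rho$, provided that $k$ is much larger than $\log n$.

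At such lengths the graph is far from a tree, so the theorems of \cite{DH} cannot be applied. Moments of walk counts are then dominated by rare dense subgraphs, around which a walk can travel in exponentially many ways. We avoid these by writing the generating function of walks as a ratio of two determinants, in which each arc is used at most once, and by truncating all power series at degree $n^\delta$.

Section \ref{sec:results} gives the general model and results. Section \ref{sec:discussion} discusses the assumptions, the origin of the methods and some examples. The proofs are in Section \ref{sec:proofs}. Appendix \ref{app:useful} collects algebraic facts, and Appendix \ref{app:prop} proves the main combinatorial estimate.

\section{Main results}\label{sec:results}

Fix $r\ge1$. For $a,b\in[r]$ let $\nu_{ab}$ be a finite measure on $[-1,1]^2\setminus\{(0,0)\}$, such that $\nu_{ba}$ is the image of $\nu_{ab}$ under exchange of the two coordinates. Each vertex $i$ has a type $\sigma_i\in[r]$. Given the types, the pairs $(w_{ij},w_{ji})$, $i<j$, are independent. Their law is $n^{-1}\nu_{\sigma_i\sigma_j}$, with the remaining mass placed at $(0,0)$. We say that $\{i,j\}$ is an edge of the graph if $(w_{ij},w_{ji})\ne(0,0)$. As before, $B=B_w$ has eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$, counted with algebraic multiplicity.

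\subsubsection*{Assumption on the types}

Let $\pi^{(n)}_a$ be the proportion of vertices of type $a$.
\begin{enumerate}[label=(H1),ref=(H1)]
\item\label{H1} There are a probability vector $\pi$ with positive entries and a random vector $\zeta$ such that $\sqrt n(\pi^{(n)}-\pi)\dto\zeta$.
\end{enumerate}
This covers independent types with law $\pi$, for which $\zeta$ is Gaussian. It also covers classes of prescribed sizes $n\pi_a+O(1)$, for which $\zeta=0$.

\subsubsection*{Spectral assumption}

Define $r\times r$ matrices by
\[
 p(a,b)=\int u\,\nu_{ab}(\mathrm du,\mathrm dv),\qquad q(a,b)=\int u^2\,\nu_{ab}(\mathrm du,\mathrm dv),\qquad \tilde q(a,b)=\int uv\,\nu_{ab}(\mathrm du,\mathrm dv),
\]
and, with $\Pi=\diag(\pi)$, put
\[
 M=p\Pi,\qquad Q=q\Pi,\qquad \tilde Q=\tilde q\Pi .
\]
Thus $M$ and $Q$ are the first and second moment matrices of the weighted branching process that describes the graph locally.
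\begin{enumerate}[label=(H2),ref=(H2)]
\item\label{H2} Some power of $Q$ has positive entries, and the Perron eigenvalue $\rho$ of $Q$ satisfies $\rho>1$.
\end{enumerate}
Put $\theta=\sqrt\rho$. List the eigenvalues of $M$, with algebraic multiplicity, so that
\[
 |\mu_1|\ge\dots\ge|\mu_m|>\theta\ge|\mu_{m+1}|\ge\dots\ge|\mu_r| ,
\]
where $0\le m\le r$. We call $\mu_1,\dots,\mu_m$ \emph{large}. For an eigenvalue $\mu$ of $M$, let $m_\mu$ be its algebraic multiplicity, $P_\mu$ its spectral projection and $\kappa_\mu$ the size of its largest Jordan block.

\subsubsection*{Results}

Assumptions \ref{H1} and \ref{H2} are in force from now on. Let $G_1,G_2,\dots$ be centred real Gaussian $r\times r$ matrices, independent of each other and of $\zeta$, with
\begin{equation}\label{eq:cov}
 \E[G_k(a,b)G_k(a',b')]=\mathbf 1_{\{(a',b')=(a,b)\}}\,\pi_aQ^k(a,b)+\mathbf 1_{\{(a',b')=(b,a)\}}\,\pi_a\tilde Q^k(a,b).
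\end{equation}
These covariances are $O(\rho^k)$, so the series
\[
 \cG(z)=\diag(\zeta)+\sum_{k\ge1}G_kz^k
\]
converges almost surely for $|z|<1/\theta$. For a large eigenvalue $\mu$, define
\begin{equation}\label{eq:Psi}
 \Psi_\mu(t)=t^{m_\mu}\det\Big(I-t^{-\kappa_\mu}(M-\mu)^{\kappa_\mu-1}P_\mu\,p\,\cG(1/\mu)\Big).
\end{equation}
The rank of $(M-\mu)^{\kappa_\mu-1}P_\mu$ is at most $m_\mu/\kappa_\mu$. Hence $\Psi_\mu$ is a monic polynomial of degree $m_\mu$.

\begin{theorem}[Outliers]\label{thm:outliers}
Let $\mu$ be a large eigenvalue. W.h.p., a sufficiently small fixed disc centred at $\mu$ contains exactly $m_\mu$ eigenvalues $\lambda$ of $B$. The unordered collection of the numbers
\[
 n^{1/(2\kappa_\mu)}(\lambda-\mu)
\]
converges in distribution to the collection of roots of $\Psi_\mu$. The convergence holds jointly over all large $\mu$.
\end{theorem}

If $\kappa_\mu=1$, the roots of $\Psi_\mu$ are the eigenvalues of $P_\mu p\,\cG(1/\mu)$ on the range of $P_\mu$. The stochastic block model is the case $\nu_{ab}=p(a,b)\delta_{(1,1)}$, in which $M=Q=\tilde Q$. Write $\langle u,v\rangle=\sum_a\pi_au_av_a$.

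\begin{corollary}[Block model]\label{cor:sbm}
In the stochastic block model, let $\mu$ be a simple large eigenvalue. Let $\varphi$ be a real eigenvector with $\langle\varphi,\varphi\rangle=1$, and let $\varphi^2$ be its entrywise square. The eigenvalue $\lambda$ of $B$ nearest to $\mu$ satisfies
\[
 \sqrt n(\lambda-\mu)\dto \mu\sum_a\zeta_a\varphi_a^2+\xi,
\]
where $\xi$ is centred Gaussian, independent of $\zeta$, with variance $2\mu^2\big\langle\varphi^2,(\mu^2-M)^{-1}M\varphi^2\big\rangle$.
\end{corollary}

We next subtract the outliers from the traces.

\begin{theorem}[Traces]\label{thm:traces}
There is $c>0$ such that, if $k=k_n\to\infty$ through even integers and $k\le n^c$, then
\[
 \frac{\tr B^k-\sum_{i=1}^m\lambda_i^k}{\sqrt{v_k}}\dto\mathcal N(0,1),\qquad v_k=k\big(\tr Q^k+\tr\tilde Q^k\big).
\]
If $\tilde q$ has non-negative entries, $k$ need not be even.
\end{theorem}

\begin{theorem}[Edge]\label{thm:edge}
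There is $c>0$ such that w.h.p.
\[
 \big||\lambda_j|-\sqrt\rho\,\big|\le n^{-c}\qquad\text{for all } m<j\le m+n^c .
\]
\end{theorem}

\begin{remark}~
\begin{itemize}
\item The variance in Corollary \ref{cor:sbm} can be read from the branching process. Start the multi-type Poisson Galton--Watson tree with mean matrix $M$ from type $a$, and let $W(a)$ be the limit of the martingale $\mu^{-k}\sum_{|v|=k}\varphi(\sigma_v)$. The vector $s_a=\E[W(a)^2]$ solves $s=\varphi^2+\mu^{-2}Ms$. So the variance of $\xi$ is $2\langle\varphi^2,Ms\rangle$.
\item The centring in Theorem \ref{thm:traces} has to be random. In the Erd\H{o}s--R\'enyi case $\lambda_1^k-d^k$ has order $kd^k/\sqrt n$. This exceeds $\sqrt{v_k}$ once $kd^k\gg n$.
\item The exponent $c$ depends only on $(\nu_{ab})$ and $\pi$. It is small, and we do not determine the true scale of the fluctuations at the edge.
\end{itemize}
\end{remark}

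\section{Discussion}\label{sec:discussion}

\subsubsection*{Assumption \ref{H2}}

For the block model, $\rho>1$ is the condition for a giant component. For weighted graphs it says that $\sqrt\rho$ exceeds the bound on the weights, which we have normalised to one. Some such condition is needed, because short cycles with heavy weights appear with positive probability and can create eigenvalues of their own. The same competition appears in the thresholds of \cite{SM,BCN}. We do not assume that the types have equal mean degrees.

\subsubsection*{Origin of the methods}

We follow \cite{DH} in allowing Jordan blocks, and we use several existing ideas. Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG} bounded the spectral radius of a matrix with independent entries through second moments of its reversed characteristic polynomial. Coste \cite{Cos} did so for sparse directed graphs. Both work on compact subsets of an open disc, which gives errors $o(1)$. Centred self-avoiding paths were used for the block model in \cite{MNS2,HS}. Gaussian limits for centred subgraph counts go back to Janson \cite{Jan94}, and Banerjee \cite{Ban} treated centred cycles of growing length when the mean degree diverges. The fractional powers attached to Jordan blocks come from Lidskii's perturbation theory \cite{MBO}, and were found for dense random matrices in \cite{BR}.

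The new step is Proposition \ref{prop:saw}. It compares centred non-backtracking walks with self-avoiding ones up to a polynomial length, in a norm taken at the critical radius $1/\theta$ itself. Our account of the random matrix literature is from memory and may miss very recent preprints. No proof below relies on a result from that literature.

\subsubsection*{Examples}

\begin{example}[Two communities]\label{ex:two}
Take two types with $\pi=(1/2,1/2)$. Let the edge probability be $\alpha/n$ within a type and $\alpha'/n$ between types, where $\alpha,\alpha'>0$. Put $d=(\alpha+\alpha')/2$ and $\mu=(\alpha-\alpha')/2$, and suppose that $\mu^2>d$. The eigenvectors of $M$ are $(1,1)$ and $(1,-1)$, and $\zeta$ drops out because its entries sum to zero. Theorem \ref{thm:outliers} and \eqref{eq:cov} give
\[
 \sqrt n\begin{pmatrix}\lambda_1-d\\ \lambda_2-\mu\end{pmatrix}\dto
 \mathcal N\left(0,\begin{pmatrix}\dfrac{2d^2}{d-1}&\dfrac{2d\mu}{d-1}\\[3mm] \dfrac{2d\mu}{d-1}&\dfrac{2d\mu^2}{\mu^2-d}\end{pmatrix}\right).
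\]
Thus $\lambda_1+\lambda_2$ and $\lambda_1-\lambda_2$ estimate $\alpha$ and $\alpha'$ from the unlabelled graph at rate $n^{-1/2}$, with explicit Gaussian errors. Mossel, Neeman and Sly \cite{MNS1} showed that consistent estimation is possible for $\mu^2>d$ and impossible for $\mu^2<d$.
\end{example}

\begin{example}[Oriented graphs]
Suppose that $w_{ij}w_{ji}=0$ always. By Lemma \ref{lem:IB}, the non-zero eigenvalues of $B$ are those of the weighted adjacency matrix $(w_{ij})$. With one type and $\nu=d\delta_{(1,0)}+d\delta_{(0,1)}$, $d>1$, we get a random oriented graph of mean out-degree $d$. Its Perron eigenvalue satisfies $\sqrt n(\lambda_1-d)\dto\mathcal N(0,d^2/(d-1))$, and w.h.p.\ $\big||\lambda_2|-\sqrt d\,\big|\le n^{-c}$.
\end{example}

\begin{example}[A Jordan block]
Take an oriented graph with two classes of equal size. Within a class, each arc is present with probability $4/n$ and has weight $1$. Between classes, each arc is present with probability $2/n$. Arcs from class 1 to class 2 have weight $1$, and arcs from class 2 to class 1 have a uniform random sign. Then
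\[
 M=\begin{pmatrix}2&1\\0&2\end{pmatrix},\qquad Q=\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad \tilde Q=0,\qquad\rho=3 .
\]
The eigenvalue $2$ is large, and $\Psi_2(t)=t^2-\xi$, where $\xi$ is four times the $(2,1)$ entry of $\cG(1/2)$. By \eqref{eq:cov}, $\xi\sim\mathcal N(0,32/3)$. The two outliers therefore behave like $2\pm n^{-1/4}\sqrt\xi$.
\end{example}

\section{Proofs of the main results}\label{sec:proofs}

Given the types, the law of the spectrum depends only on $\pi^{(n)}$. By Skorokhod's representation and bounded convergence, we may assume that the types are deterministic and that $\sqrt n(\pi^{(n)}-\pi)$ converges to a constant vector $\zeta$. The letters $C,c$ denote positive constants depending only on $(\nu_{ab})$ and $\pi$, and all estimates are for $n$ large enough.

Fix $\eta\in(1,\theta)$, and define the centred weights
\[
 x_{ij}=w_{ij}-p(\sigma_i,\sigma_j)/n,\qquad i\ne j .
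\]
The pairs $(x_{ij},x_{ji})$, $i<j$, are independent and centred. Moreover $|x_{ij}|\le\eta$ and $\E[x_{ij}^2]\le q(\sigma_i,\sigma_j)/n$. The entries of $Q^\ell$ are at most $C\rho^\ell$, and $(\pi_a^{(n)}/\pi_a)^\ell\le2$ for $\ell\le n^{1/3}$. Hence, for all vertices $i_0,i_\ell$,
\begin{equation}\label{eq:path}
 \sum_{i_1,\dots,i_{\ell-1}}\ \prod_{t=1}^\ell\frac{q(\sigma_{i_{t-1}},\sigma_{i_t})}{n}\le\frac{C\rho^\ell}{n},\qquad 1\le\ell\le n^{1/3}.
\end{equation}
Let $V$ be the $n\times r$ matrix with entries $V(i,a)=\mathbf 1_{\{\sigma_i=a\}}$.

\subsection{Separating the large modes}

Let $L=\lfloor n^\delta\rfloor$, where $\delta>0$ is small. We work in the algebra $\cA=\mathbb C[z]/(z^{L+1})$, whose elements we identify with polynomials of degree at most $L$. It carries the submultiplicative norm
\[
 \Big\|\sum_{k=0}^Lu_kz^k\Big\|=\sum_{k=0}^L|u_k|\,\theta^{-k}.
\]
For matrices over $\cA$ we define $\|\cdot\|$ and $\|\cdot\|_{\HS}$ by the same formula, with the operator norm or the Hilbert--Schmidt norm of $u_k$ in place of $|u_k|$. The usual inequalities between these norms remain valid. For example, $\|\tr(uv)\|\le\|u\|_{\HS}\|v\|_{\HS}$. Elements with constant term $1$ have an inverse and a logarithm in $\cA$. We write $[z^k]u=u_k$.

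We write $\xi_n\prec a_n$ if $\xi_n\le L^Ca_n$ w.h.p., for a constant $C$ that does not depend on $\delta$. We use finitely many such bounds. So we may, and do, take $\delta$ so small that every quantity shown to be $\prec n^{-1/2}$ is w.h.p.\ at most $n^{-1/4}$.

Consider the following formal power series in indeterminates $y=(y_{ij})$. The weight of a walk is the product of the $y_{ij}$ over its steps, and a walk is non-backtracking if no step reverses the previous one.
\begin{itemize}
\item $Z=\det(I-B_y)$.
\item $R_{ij}$ is the total weight of the non-backtracking walks from $i$ to $j$, and $S_{ij}$ is that of the self-avoiding ones. Both include the walk of length zero if $i=j$, so $S_{ii}=1$.
\item $T=\sum_{k\ge1}\tr B_y^k$ is the total weight of the closed, cyclically non-backtracking walks. $T^\circ$ is the part coming from walks that wind one or more times around a single cycle.
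\end{itemize}
For such a series $\Phi$, let $\Phi_k$ be its homogeneous part of degree $k$. The substitution $y=zx$ sends $\Phi$ to $\sum_{k\le L}\Phi_k(x)z^k\in\cA$, and it respects sums and products. In this section the letters above always denote the substituted series, and $\Phi_k$ means $\Phi_k(x)$.

\begin{proposition}\label{prop:saw}
If $\delta$ is small enough, then
\[
 \|R-S\|_{\HS}\prec1,\qquad\|V^{\mathsf T}(R-S)V\|\prec1,\qquad\|T-T^\circ\|\prec n^{-1/2}.
\]
\end{proposition}

The proof is in Appendix \ref{app:prop}. The series $S$ and $T^\circ$ are easy to bound, because the weights of self-avoiding paths or cycles with different edge sets are orthogonal. An edge set supports at most two directed paths. So \eqref{eq:path} gives, for $1\le k\le L$,
\begin{equation}\label{eq:S}
 \E[S_k(i,j)^2]\le C\rho^k/n,\qquad
 \E\big[\|S_kV\|_{\HS}^2+\|V^{\mathsf T}S_k\|_{\HS}^2+\|V^{\mathsf T}S_kV\|_{\HS}^2\big]\le Cn\rho^k .
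\end{equation}
Put
\[
 G_{n,k}=n^{-1/2}\,V^{\mathsf T}S_kV,\qquad \cC_k=\sum_{i_1,\dots,i_k\text{ distinct}}x_{i_1i_2}x_{i_2i_3}\cdots x_{i_ki_1},
\]
with the convention $\cC_1=\cC_2=0$. The difference $T_k^\circ-\cC_k$ comes from cycles of length $\ell\le k/2$ that are traversed at least twice. By \eqref{eq:path} again,
\begin{equation}\label{eq:C}
 \E[\cC_k^2]\le Ck\rho^k,\qquad \E|T_k^\circ-\cC_k|\le C\sum_{\ell\le k/2}\rho^\ell\eta^{k-2\ell}\le C\theta^k .
\end{equation}

The next lemma restores the mean of the weights. Its effect is contained in an $r\times r$ determinant.

\begin{lemma}\label{lem:reduction}
There is a random $r\times r$ matrix $\Gamma$ over $\cA$ such that $f=\det(I-zp\Gamma)\in\cA$ and $\Gamma$ satisfy:
\begin{enumerate}[label=(\roman*)]
\item $\big\|\Gamma-\diag(\pi^{(n)})-n^{-1/2}\sum_{k=1}^LG_{n,k}z^k\big\|\prec n^{-1}$, and in particular $\|\Gamma-\Pi\|\prec n^{-1/2}$;
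\item $\|f\cdot(I-zB)^{-1}\|\prec n^2$;
\item w.h.p., $\big|\tr B^k+k[z^k]\log f-T_k^\circ\big|\le C\theta^k$ for all $1\le k\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_y$ be the $n\times n$ matrix of Lemma \ref{lem:IB}, so that $R=H_{zx}^{-1}$. Define $\cE$ by
\begin{equation}\label{eq:Edef}
 H_{zw}=H_{zx}+\cE-\frac zn\,VpV^{\mathsf T}.
\end{equation}

\emph{Step 1: the matrix $\cE$ is small.} Let $\varepsilon_{ij}=\mathbf 1_{\{\{i,j\}\text{ is an edge}\}}+1/n$. Since $|w_{ij}-x_{ij}|\le C/n$, every monomial $u$ of degree $k\ge2$ in two variables satisfies
\begin{equation}\label{eq:mono}
 |u(w_{ij},w_{ji})-u(x_{ij},x_{ji})|\le Ck\eta^k\varepsilon_{ij}/n .
\end{equation}
Off the diagonal, the terms of degree one in $\cE$ cancel. Therefore
\begin{equation}\label{eq:Eentries}
 |[z^k]\cE_{ij}|\le Ck\eta^k\,\frac{\varepsilon_{ij}}n\quad(i\ne j),\qquad |[z^k]\cE_{ii}|\le Ck\eta^k\,\frac{1+\deg(i)}n .
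\end{equation}
W.h.p.\ all degrees are at most $\log n$ and their sum is at most $Cn$. Bounding row and column sums, and using $\eta<\theta$, we get $\|\cE\|\prec n^{-1}$. Hence also $\|\cE\|_{\HS}\prec n^{-1/2}$.

\emph{Step 2: proof of (i).} By Proposition \ref{prop:saw}, \eqref{eq:S} and $\|V\|\le\sqrt n$, the Hilbert--Schmidt norms of $R$, $RV$ and $V^{\mathsf T}R$ are all $\prec n^{1/2}$. Thus $\|R\cE\|_{\HS}\prec n^{-1/2}$, and $\|(I+R\cE)^{-1}\|\le2$ w.h.p. Put
\[
 \tilde R=(H_{zx}+\cE)^{-1}=R-R\cE(I+R\cE)^{-1}R,\qquad\Gamma=n^{-1}V^{\mathsf T}\tilde RV .
\]
W.h.p.\ $\|V^{\mathsf T}(\tilde R-R)V\|\le2\|V^{\mathsf T}R\|\,\|\cE\|\,\|RV\|$, which is $\prec1$. Proposition \ref{prop:saw} now gives $\|\Gamma-n^{-1}V^{\mathsf T}SV\|\prec n^{-1}$. This is the first claim in (i), and the second follows from \eqref{eq:S}.

\emph{Step 3: proof of (ii).} The Woodbury identity, applied to \eqref{eq:Edef}, gives
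\[
 fH_{zw}^{-1}=f\tilde R+\frac zn\,\tilde RV\operatorname{adj}(I-zp\Gamma)\,pV^{\mathsf T}\tilde R .
\]
Since $\|\tilde R\|\prec n^{1/2}$ and $\|\Gamma\|\le C$ w.h.p., the norm of this matrix is $\prec n$. Now use \eqref{eq:resolvent} with $y=zw$. There $\|K_{zw}\|\le\sum_k\theta^{-k}\le C$, and $A_{zw}$ and $\hat A$ have norm at most $\sqrt n$.

\emph{Step 4: proof of (iii).} By \eqref{eq:IB}, \eqref{eq:Edef} and Sylvester's determinant identity,
\begin{equation}\label{eq:factor}
 \det(I-zB)=Z\cdot f\cdot\det(I+R\cE)\cdot\prod_{i<j}\frac{1-z^2w_{ij}w_{ji}}{1-z^2x_{ij}x_{ji}} .
\end{equation}
Apply $-k[z^k]\log$ to both sides. The left side gives $\tr B^k$. The factor $Z$ gives $T_k$, and w.h.p.\ $|T_k-T_k^\circ|\le\theta^k$ for all $k\le L$. By \eqref{eq:mono}, the last product contributes at most $Ck^2\eta^k\le C\theta^k$ w.h.p.

For the remaining factor, expand $\log\det(I+R\cE)=\tr\log(I+R\cE)$. This gives
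\[
 \|\log\det(I+R\cE)-\tr(R\cE)\|\le\sum_{j\ge2}\|R\cE\|_{\HS}^j\prec n^{-1}.
\]
Write $R=(I+zS_1)+S'+(R-S)$, where $S'=\sum_{k\ge2}S_kz^k$. By \eqref{eq:Eentries}, w.h.p.\ $|[z^k]\tr((I+zS_1)\cE)|\le Ck\eta^k$ for all $k$. Next, $\|\tr((R-S)\cE)\|\le\|R-S\|_{\HS}\|\cE\|_{\HS}\prec n^{-1/2}$. Finally, $S'$ has zero diagonal. For $i\ne j$ the paths counted by $S'_{ij}$ do not use the pair $\{i,j\}$, so $S'_{ij}$ is independent of $\cE_{ji}$. By \eqref{eq:S} and \eqref{eq:Eentries},
\[
 \E\|\tr(S'\cE)\|\le\sum_{i\neq j}\E\|S'_{ij}\|\ \E\|\cE_{ji}\|\le n^2\cdot\frac{CL}{\sqrt n}\cdot\frac C{n^2}.
\]
So this factor, too, contributes at most $C\theta^k$ for all $k\le L$, w.h.p.
\end{proof}

Fix $\theta_1>\theta$, with $\theta_1<|\mu_m|$ if $m\ge1$. Although $f$ is only a truncated series, its zeros determine the outliers very precisely.

\begin{lemma}\label{lem:location}
W.h.p.\ the polynomial $f$ has exactly $m$ zeros in $\{|z|<1/\theta_1\}$. They can be written $1/\hat\lambda_1,\dots,1/\hat\lambda_m$, where $\hat\lambda_i\to\mu_i$ in probability. Moreover, w.h.p.:
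\begin{enumerate}[label=(\roman*)]
\item $\big|\tr B^k-\sum_{i=1}^m\hat\lambda_i^k-T_k^\circ\big|\le C\theta^k$ for all $1\le k\le L$;
\item $\lambda_1,\dots,\lambda_m$ can be matched with $\hat\lambda_1,\dots,\hat\lambda_m$ with errors at most $\e^{-cL}$;
\item $|\lambda_{m+1}|\le\theta\,(1+CL^{-1}\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: factorising $f$.} Write $f_0=\det(I-zM)=g_0h_0$, where
\[
 g_0=\prod_{i\le m}(1-\mu_iz),\qquad h_0=\prod_{i>m}(1-\mu_iz).
\]
By Lemma \ref{lem:reduction}(i), $\|f-f_0\|\prec n^{-1/2}$. This norm bounds $|f-f_0|$ on $\{|z|\le1/\theta\}$, so the claims about the zeros follow from Rouch\'e's theorem. Put $g=\prod_{i\le m}(1-\hat\lambda_iz)$, and let $h$ be the polynomial $f/g$.

The first $m$ power sums of the zeros of $g$ are the integrals of $z^jf'/(2\pi\mathrm if)$ over the circle $|z|=1/\theta_1$. They differ from those for $g_0$ by at most $C\|f-f_0\|$. Newton's identities then give $\|g-g_0\|\prec n^{-1/2}$. Now
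\[
 g\,(h-h_0)=(f-f_0)+(g_0-g)h_0,
\]
so $m$ applications of Lemma \ref{lem:division} give $\|h-h_0\|\prec n^{-1/2}$. As $|\mu_i|\le\theta$ for $i>m$, we have $\|h_0^{-1}\|\le(L+1)^r$ in $\cA$. Consequently
\[
 \|h^{-1}\|\prec1,\qquad\|\log h-\log h_0\|\prec n^{-1/2}.
\]
Since $-k[z^k]\log g=\sum_{i\le m}\hat\lambda_i^k$ and $|k[z^k]\log h_0|\le r\theta^k$, part (i) follows from Lemma \ref{lem:reduction}(iii).

\emph{Step 2: locating the spectrum.} By Lemma \ref{lem:reduction}(ii) and the bound on $h^{-1}$, w.h.p.\ $\|g\cdot(I-zB)^{-1}\|\le n^3$. The coefficient of $z^L$ in this series is $B^{L-m}\hat g(B)$, where $\hat g(\lambda)=\prod_{i\le m}(\lambda-\hat\lambda_i)$. Hence every eigenvalue $\lambda$ of $B$ satisfies
\begin{equation}\label{eq:annihilate}
 |\lambda|^{L-m}\,|\hat g(\lambda)|\le n^3\theta^L .
\end{equation}
If $|\lambda|\le\theta_1$, then $|\hat g(\lambda)|\ge c$, and so
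\begin{equation}\label{eq:bulk}
 |\lambda|^{L-m}\le Cn^3\theta^{L},\qquad|\lambda|\le\theta\,(1+CL^{-1}\log n).
\end{equation}
Let $\Lambda$ be the multiset of eigenvalues with $|\lambda|>\theta_1$. If $m=0$, then \eqref{eq:annihilate} shows that $\Lambda$ is empty, and we are done. Otherwise it shows that each element of $\Lambda$ is within $o(1)$ of some $\hat\lambda_i$.

\emph{Step 3: multiplicities.} Let $\mathbb A=\{\theta_1\le|s|\le|\mu_1|+1\}$. W.h.p.\ the $\hat\lambda_i$ and the elements of $\Lambda$ lie in $\mathbb A$, at distance at least $c$ from its boundary. Fix $0\le j\le m$ and define
\[
 u(\lambda)=\frac1{2\pi\mathrm i}\oint_{\partial\mathbb A}s^{\,j-L+m}\,\frac{\hat g(s)-\hat g(\lambda)}{(s-\lambda)\,\hat g(s)}\,\mathrm ds .
\]
This is a polynomial of degree less than $m$, with coefficients $O(\theta_1^{-L})$. By Cauchy's formula,
\[
 |u(\lambda)-\lambda^{j-L+m}|\le C\theta_1^{-L}|\hat g(\lambda)|\qquad\text{for }\lambda\in\Lambda\cup\{\hat\lambda_1,\dots,\hat\lambda_m\}.
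\]
Put $\tilde u(\lambda)=\lambda^{L-m}u(\lambda)$ and $\epsilon=(\theta/\theta_1)^L$. Then $\tilde u(\hat\lambda_i)=\hat\lambda_i^j$. By \eqref{eq:annihilate}, $\tilde u(\lambda)=\lambda^j+O(n^3\epsilon)$ for $\lambda\in\Lambda$. By \eqref{eq:bulk}, $\tilde u(\lambda)=O(n^3\epsilon)$ for the other eigenvalues. There are fewer than $n^2$ eigenvalues, so
\[
 \tr\tilde u(B)=\sum_{\lambda\in\Lambda}\lambda^j+O(n^5\epsilon).
\]
On the other hand, (i) and \eqref{eq:C} show that w.h.p.\ $|\tr B^k-\sum_i\hat\lambda_i^k|\le n\theta^k$ for all $1\le k\le L$. Hence $\tr\tilde u(B)=\sum_i\hat\lambda_i^j+O(n\epsilon)$. Comparing the two expressions,
\[
 \sum_{\lambda\in\Lambda}\lambda^j=\sum_{i=1}^m\hat\lambda_i^j+O(n^5\epsilon),\qquad0\le j\le m .
\]
The case $j=0$ shows that $\Lambda$ has $m$ elements. These are $\lambda_1,\dots,\lambda_m$, and (iii) follows from \eqref{eq:bulk}. The other cases show that the coefficients of $\prod_{i\le m}(\lambda-\lambda_i)$ and of $\hat g$ differ by $O(n^5\epsilon)$. The multiset of roots of a monic polynomial of degree $m$ is locally $1/m$-H\"older in the coefficients, which gives (ii).
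\end{proof}

\subsection{Outliers}

\begin{lemma}\label{lem:paths}
As $n\to\infty$, $(G_{n,k})_{k\ge1}$ converges to $(G_k)_{k\ge1}$ in finite dimensional distributions.
\end{lemma}

\begin{proof}
Expand the expectation of a product of $N$ entries as a sum over $N$-tuples of self-avoiding paths of fixed lengths. A tuple contributes zero unless every edge of its union is used at least twice. In that case each component of the union contains at least two of the paths.

The tuples whose union has $v$ vertices and $e$ edges contribute $O(n^{v-e-N/2})$ in total. Now $v-e$ is at most the number of components, which is at most $N/2$. So in the limit we keep only tuples with $N/2$ components, each consisting of two paths with the same edge set. Two such paths are equal or are reverses of each other. These cases give the two terms of \eqref{eq:cov}, because $n\E[x_{ij}^2]=q(\sigma_i,\sigma_j)+O(1/n)$ and $n\E[x_{ij}x_{ji}]=\tilde q(\sigma_i,\sigma_j)+O(1/n)$. The moments therefore converge to those given by Wick's formula.
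\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outliers}]
The number of eigenvalues near $\mu$ is given by Lemma \ref{lem:location}. By part (ii) of that lemma, it is enough to prove the limit law for the $\hat\lambda_i$.

Put $\cG_n(z)=\sqrt n(\Gamma(z)-\Pi)$. By \eqref{eq:S}, $\E\sum_{k_0<k\le L}\|G_{n,k}\|\theta_1^{-k}\le C(\theta/\theta_1)^{k_0}$. Together with Lemmas \ref{lem:reduction}(i) and \ref{lem:paths}, this shows that $\cG_n\dto\cG$ in the uniform topology on $\{|z|\le1/\theta_1\}$.

The polynomial $\det(I-zp\Gamma(z))$, computed without truncation, agrees with $f$ up to degree $L$. W.h.p.\ its $k$-th coefficient is at most $C\theta^k$ for every $k$. The two polynomials therefore differ by $O(\e^{-cL})$ on $\{|z|\le1/\theta_1\}$. So, uniformly for $\lambda$ near $\mu$,
\begin{equation}\label{eq:secular}
 \lambda^rf(1/\lambda)=\det\big(\lambda-M-n^{-1/2}p\,\cG_n(1/\lambda)\big)+O(\e^{-cL}).
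\end{equation}
By Skorokhod's representation, we may assume that almost surely $\cG_n\to\cG$ and \eqref{eq:secular} holds for large $n$.

Write $\kappa=\kappa_\mu$ and $\lambda=\mu+tn^{-1/(2\kappa)}$. Locally uniformly in $t\ne0$, the Jordan decomposition of $M$ gives
\[
 n^{m_\mu/(2\kappa)}\det(\lambda-M)\to c_\mu t^{m_\mu},\qquad n^{-1/2}(\lambda-M)^{-1}\to t^{-\kappa}(M-\mu)^{\kappa-1}P_\mu ,
\]
where $c_\mu\ne0$. Factoring $\det(\lambda-M)$ out of \eqref{eq:secular}, we obtain
\[
 n^{m_\mu/(2\kappa)}\,\lambda^rf(1/\lambda)\to c_\mu\Psi_\mu(t).
\]
By the maximum principle, this convergence is locally uniform on all of $\mathbb C$. By Hurwitz's theorem, $m_\mu$ zeros of the left side converge to the roots of $\Psi_\mu$. These account for all the $\hat\lambda_i$ near $\mu$. The same $\cG_n$ is used for every $\mu$, so the convergence is joint.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sbm}]
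Since $p$ is symmetric, $P_\mu=\varphi\varphi^{\mathsf T}\Pi$ and $\varphi^{\mathsf T}\Pi p=\mu\varphi^{\mathsf T}$. The root of $\Psi_\mu$ is therefore $\mu\,\varphi^{\mathsf T}\cG(1/\mu)\varphi$. By \eqref{eq:cov}, $\varphi^{\mathsf T}G_k\varphi$ has variance $2\langle\varphi^2,M^k\varphi^2\rangle$. Multiply by $\mu^{2-2k}$ and sum over $k\ge1$.
\end{proof}

\subsection{Traces}

The matrix $\tilde q$ is symmetric, so $\tilde Q$ has real eigenvalues. Hence $\tr\tilde Q^k\ge0$ if $k$ is even, and the same holds for all $k$ if $\tilde q\ge0$. Also $|\tilde q(a,b)|\le\hat q(a,b):=\sqrt{q(a,b)q(b,a)}$. Along a closed sequence of types, the product of $\hat q$ is at most the average of the products of $q$ in the two directions. This gives $|\tr\tilde Q^k|\le\tr Q^k$. Thus, for the values of $k$ in Theorem \ref{thm:traces},
\begin{equation}\label{eq:vk}
 (1-o(1))\,k\rho^k\le v_k\le(2+o(1))\,k\rho^k .
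\end{equation}

\begin{lemma}\label{lem:cycles}
Let $k\to\infty$ with $k^{17}=o(n)$, and suppose that $k$ is even or $\tilde q\ge0$. Then $\cC_k/\sqrt{v_k}\dto\mathcal N(0,1)$.
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:traces}]
We prove it for all $k\le\sqrt L$, taking $\delta<2/17$. By Lemma \ref{lem:location}(ii), w.h.p.
\[
 \Big|\sum_{i\le m}\lambda_i^k-\sum_{i\le m}\hat\lambda_i^k\Big|\le C^k\e^{-cL}\le1 .
\]
Hence, by Lemma \ref{lem:location}(i) and \eqref{eq:C}, the variables $\theta^{-k}\big(\tr B^k-\sum_{i\le m}\lambda_i^k-\cC_k\big)$ are tight. Since $\theta^k=o(\sqrt{v_k})$, the result follows from Lemma \ref{lem:cycles}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cycles}]
For an unoriented cycle $\gamma$ of length $k$ in the complete graph, let $a_\gamma$ and $a'_\gamma$ be the products of $x$ along its two orientations. Then $\cC_k=\sum_\gamma X_\gamma$, where $X_\gamma=k(a_\gamma+a'_\gamma)$. These variables are centred and orthogonal.

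\emph{Step 1: the variance.} With $i_{k+1}=i_1$,
\[
 \E[\cC_k^2]=k\sum_{i_1,\dots,i_k\text{ distinct}}\Big(\prod_{t=1}^k\E[x_{i_ti_{t+1}}^2]+\prod_{t=1}^k\E[x_{i_ti_{t+1}}x_{i_{t+1}i_t}]\Big).
\]
By Cauchy--Schwarz, $p(a,b)^2\le Cq(a,b)$. So, for vertices of types $a$ and $b$,
\[
 n\E[x_{ij}^2]=q(a,b)(1+O(1/n)),\qquad n\E[x_{ij}x_{ji}]=\tilde q(a,b)+O(\hat q(a,b)/n).
\]
The number of sequences of distinct vertices with types $a_1,\dots,a_k$ is $n^k\prod_t\pi_{a_t}\,(1+O(k/\sqrt n))$. Hence $\E[\cC_k^2]=v_k+o(k\tr Q^k)=(1+o(1))v_k$.

\emph{Step 2: clusters of at least three cycles.} Fix $j\ge3$. We claim that
\begin{equation}\label{eq:cluster}
 (k\rho^k)^{-j/2}\sum_{\gamma_1\cup\dots\cup\gamma_j\text{ connected}}\big|\E[X_{\gamma_1}\cdots X_{\gamma_j}]\big|\to0 .
\end{equation}
By \eqref{eq:path}, the tuples with $\gamma_1=\dots=\gamma_j$ contribute at most $C_jk^{j/2}(\eta/\theta)^{(j-2)k}$, which tends to zero.

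For any other tuple, let $e$ be the number of edges of the union, and let $\chi\ge1$ be $e$ minus its number of vertices. Add the cycles one at a time, keeping the union connected. Each cycle after the first that brings a new edge raises $\chi$ by at least one. Hence $e\le(\chi+1)k$. The expectation vanishes unless every edge is used at least twice, so we may also assume that $2e\le jk$. It follows that
\[
 k^{j/2}(\eta/\theta)^{jk-2e}\le C_jk^{2\chi}.
\]
Indeed, this is clear if $j\le2\chi+2$, and otherwise $jk-2e\ge k$.

Choosing orientations turns the tuple into a monomial $x^\tau$, where $\tau$ is a doubled $\emptyset$-admissible diagram without free cycles, in the terminology of Appendix \ref{app:prop}. The union contains at most $2^{\chi+1}$ cycles, so each $\tau$ arises from at most $2^{(\chi+2)j}$ oriented tuples. By \eqref{eq:omega} and Lemma \ref{lem:count} with $D=jk$, these tuples contribute at most
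\[
 \sum_{\chi\ge1}C_jk^{2\chi}\,2^{(\chi+2)j}\Big(\frac{C(jk)^{15}}n\Big)^\chi
\]
to \eqref{eq:cluster}. This tends to zero because $k^{17}=o(n)$.

\emph{Step 3: moments.} Expand $\E[\cC_k^N]$, and sort the tuples by the partition of $[N]$ given by the components of their union. The expectation factorises over the blocks. A block of size one gives zero. By Step 1, \eqref{eq:vk} and \eqref{eq:cluster}, the partitions with a block of size at least three contribute $o(v_k^{N/2})$.

Each partition into pairs contributes the sum of $\prod_t\E[X_{\gamma_t}^2]$ over vertex-disjoint cycles $\gamma_1,\dots,\gamma_{N/2}$. Vertices of the same type are exchangeable, so the cycles through a given vertex carry a fraction at most $Ck/n$ of $\sum_\gamma\E[X_\gamma^2]$. Dropping disjointness therefore changes the sum by a factor $1+O(k^2/n)$. Thus each pairing contributes $(1+o(1))v_k^{N/2}$, and the moments of $\cC_k/\sqrt{v_k}$ converge to the standard Gaussian ones.
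\end{proof}

\subsection{The edge}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
The upper bound is Lemma \ref{lem:location}(iii). For the lower bound, let $k$ be the largest even integer not exceeding $\sqrt L$. Theorem \ref{thm:traces} was proved for this $k$. With \eqref{eq:vk}, it shows that w.h.p.
\[
 \Big|\sum_{j>m}\lambda_j^k\Big|\ge k^{1/3}\theta^k .
\]
There are fewer than $n^2$ eigenvalues, so those with $|\lambda_j|\le\theta n^{-2/k}$ contribute at most $\theta^k$ in total. By Lemma \ref{lem:location}(iii), every term has modulus at most $2\theta^k$. Hence at least $(k^{1/3}-1)/2$ indices $j>m$ satisfy
\[
 |\lambda_j|>\theta n^{-2/k}\ge\theta\Big(1-\frac{2\log n}k\Big).
\]
Since $k\sim n^{\delta/2}$, the theorem holds with $c=\delta/7$.
\end{proof}

\appendix
\section{Useful results}\label{app:useful}

The first lemma is the weighted Ihara--Bass formula, see \cite{WF}. We include its short proof. For an arc $e=(i,j)$ write $\bar e=(j,i)$. Define the matrices
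\[
 A_y(i,e)=y_e\mathbf 1_{\{e\text{ starts at }i\}},\qquad\hat A(e,j)=\mathbf 1_{\{e\text{ ends at }j\}},\qquad J_y(e,e')=y_{e'}\mathbf 1_{\{e'=\bar e\}},
\]
and put $K_y=(I+J_y)^{-1}$. Let $H_y$ be the $n\times n$ matrix with
\[
 H_y(i,i)=1+\sum_{l\ne i}\frac{y_{il}y_{li}}{1-y_{il}y_{li}},\qquad H_y(i,j)=-\frac{y_{ij}}{1-y_{ij}y_{ji}}\quad(i\ne j).
\]

\begin{lemma}\label{lem:IB}
As formal power series in $y$, we have $R=H_y^{-1}$ and
\begin{align}
 \det(I-B_y)&=\det H_y\,\prod_{i<j}(1-y_{ij}y_{ji}),\label{eq:IB}\\
 (I-B_y)^{-1}&=K_y+K_y\hat A\,H_y^{-1}A_yK_y .\label{eq:resolvent}
\end{align}
\end{lemma}

\begin{proof}
By definition, $I-B_y=(I+J_y)-\hat AA_y$ and $R=I+A_y(I-B_y)^{-1}\hat A$. The matrix $I+J_y$ is block diagonal, with one $2\times2$ block of determinant $1-y_{ij}y_{ji}$ for each pair $i<j$. Inverting the blocks gives $I-A_yK_y\hat A=H_y$. Now \eqref{eq:IB} is Sylvester's determinant identity, and the other two claims are the Woodbury identity.
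\end{proof}

The second lemma says that removing a zero well inside the disc $\{|z|\le1/\theta\}$ costs only a constant.

\begin{lemma}\label{lem:division}
Let $u$ be a polynomial of degree at most $L$ with $u(z_0)=0$, where $|z_0|\le1/\theta_1$. Then the polynomial $u(z)/(z-z_0)$ has norm at most $\theta(1-\theta/\theta_1)^{-1}\|u\|$.
\end{lemma}

\begin{proof}
The quotient equals $\sum_ku_k\sum_{j<k}z_0^{\,j}z^{k-1-j}$. The inner sum has norm at most $\theta^{1-k}\sum_{j\ge0}(\theta/\theta_1)^j$.
\end{proof}

\section{Proof of Proposition \ref{prop:saw}}\label{app:prop}

The proof has three parts. We define a class of series with moderate coefficients, and show that it is closed under products and contains $Z$, $ZR_{ij}$ and $ZT$. We then bound the expectation of any series in this class. Finally, we invert $Z$ by comparing it with an explicit series in the class.

\subsubsection*{Diagrams and tame series}

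A \emph{diagram} is a map $\tau$ from the arcs to the non-negative integers. We write $y^\tau=\prod_ey_e^{\tau(e)}$ and $|\tau|=\sum_e\tau(e)$. The \emph{multiplicity} of a pair $\{i,j\}$ is $\tau(i,j)+\tau(j,i)$. The \emph{support} of $\tau$ is the simple graph formed by the pairs of positive multiplicity, and $e(\tau)$ is its number of edges. We call $\tau$ \emph{doubled} if each of these edges has multiplicity at least two. If $\tau$ is not doubled, then $\E[x^\tau]=0$.

Let $U\subseteq[n]$. We call $\tau$ \emph{$U$-admissible} if the following conditions hold.
\begin{itemize}
\item No vertex outside $U$ has degree one in the support.
\item If $v\notin U$ has exactly two neighbours $u,u'$, then $\tau(u,v)=\tau(v,u')$ and $\tau(u',v)=\tau(v,u)$.
\end{itemize}
This property is preserved under adding diagrams and under enlarging $U$.

Let $\tau$ be $U$-admissible. A \emph{junction} is a vertex of the support that lies in $U$ or has degree at least three. A component without junctions is a cycle, which we call \emph{free}. The remaining edges split into \emph{chains}. These are paths between two junctions, possibly equal, with no junction in their interior. Along a chain or free cycle $\gamma$, the diagram takes one value in each direction. We denote the sum of these two values by $\tau_\gamma$.

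Let $\beta(\tau)$ be the number of chains, and let $\chi(\tau)$ be $e(\tau)$ minus the number of vertices of the support outside $U$. If $j$ junctions lie outside $U$, then $\chi=\beta-j$ and $3j\le2\beta$. Hence
\begin{equation}\label{eq:beta}
 \beta(\tau)\le3\chi(\tau).
\end{equation}
Put
\[
 \Omega_U(\tau)=(2+|\tau|)^{1+\beta(\tau)}\prod_{\gamma\text{ free}}(1+\tau_\gamma).
\]
A formal series is \emph{$(U,K)$-tame} if each of its monomials $y^\tau$ is $U$-admissible and has a coefficient of modulus at most $\Omega_U(\tau)^K$. Homogeneous parts of such a series are $(U,K)$-tame. A sum of two of them is $(U,K+1)$-tame.

\begin{lemma}\label{lem:product}
The product of a $(U',K')$-tame series and a $(U'',K'')$-tame series is $(U'\cup U'',K'+K''+2)$-tame.
\end{lemma}

\begin{proof}
Let $U=U'\cup U''$, let $\tau$ be $U$-admissible, and let $\tau'\le\tau$ be $U'$-admissible. Every junction of $\tau'$ is a junction of $\tau$. So each chain of $\tau'$ is a union of chains of $\tau$. The same holds for each free cycle of $\tau'$ that is not free in $\tau$. These unions are edge-disjoint, so there are at most $\beta(\tau)$ of them. Each contributes a factor at most $2+|\tau|$ to $\Omega_{U'}(\tau')$. Hence $\Omega_{U'}(\tau')\le\Omega_U(\tau)$, and likewise for $U''$.

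By admissibility, $\tau'$ is constant in each direction along every chain and free cycle of $\tau$. So there are at most $\Omega_U(\tau)^2$ ways to write $\tau=\tau'+\tau''$ with admissible summands. The lemma follows.
\end{proof}

Let $Y=\sum_\tau y^\tau$, where the sum runs over the $\emptyset$-admissible diagrams with $\beta(\tau)=0$, including $\tau=0$. These are the diagrams that consist of free cycles only.

\begin{lemma}\label{lem:tame}
There is an absolute constant $K$ such that $Y$, $T^\circ$, $Z$ and $ZT$ are $(\emptyset,K)$-tame, and $S_{ij}$ and $ZR_{ij}$ are $(\{i,j\},K)$-tame.
\end{lemma}

\begin{proof}
The monomials of $Y$, $T^\circ$ and $S_{ij}$ are admissible and have coefficients at most $1+|\tau|$.

Write $B_y=B_1\diag(y)$, where $B_1$ corresponds to all weights being one. Expanding in principal minors,
\[
 Z=\sum_F(-1)^{|F|}\det\big(B_1[F,F]\big)\,y^F,
\]
where $F$ runs over sets of arcs, viewed as diagrams with values in $\{0,1\}$. A non-zero term of the minor is a permutation of $F$. At each vertex it maps the incoming arcs bijectively to the outgoing arcs, and it never maps an arc to its reverse. So $F$ is $\emptyset$-admissible, and the image of an arc is forced unless that arc ends at a junction. At most $2\beta(F)$ arcs end at junctions. The coefficient of $y^F$ is therefore at most $|F|^{2\beta(F)}$ in modulus, and $Z$ is tame. From $\log Z=-\sum_kT_k/k$ we get $ZT=-\sum_kkZ_k$, which is also tame.

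Next, let $B_1'(e,e')=B_1(e,e')+\mathbf 1_{\{e\text{ ends at }j,\ e'\text{ starts at }i\}}$. This is a rank one perturbation of $B_1$, so the matrix determinant lemma gives
\[
 \det\big(I-B_1'\diag(y)\big)=Z\cdot\big(1+\mathbf 1_{\{i=j\}}-R_{ij}\big).
\]
Expand the left side in principal minors as before. At vertices outside $U=\{i,j\}$ the permutations obey the same rules. So each set $F$ that occurs is $U$-admissible, and its coefficient is at most $(2|F|)^{2\beta(F)}$ in modulus. By Lemma \ref{lem:product}, $Z=Z\cdot1$ is tame with respect to $U$ as well. Hence so is $ZR_{ij}$.
\end{proof}

\subsubsection*{Expectations of tame series}

For a doubled diagram, define $\omega(\tau)$ by
\begin{equation}\label{eq:omega}
 \theta^{-|\tau|}\,\E|x^\tau|=\omega(\tau)\,(\eta/\theta)^{|\tau|-2e(\tau)}.
\end{equation}
By independence, $\omega$ is a product of one factor for each chain and each free cycle. Consider one of these, of length $\ell$. Let $a,a'$ be the products of $x$ along its two directions, and let $t,t'$ be the corresponding values of $\tau$. As $t+t'\ge2$,
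\[
 |a|^t|a'|^{t'}\le\eta^{\ell(t+t'-2)}(a^2+a'^2).
\]
So its factor in $\omega$ is at most
\begin{equation}\label{eq:chain}
 \rho^{-\ell}\,\E[a^2+a'^2].
\end{equation}

\begin{lemma}\label{lem:count}
Let $|U|\le4$, $2\le D\le n^{1/3}$ and $s\ge0$. Consider the doubled $U$-admissible diagrams that have no free cycles and satisfy $|\tau|\le D$ and $\chi(\tau)=s$. The sum of $\omega(\tau)$ over these diagrams is at most $(CD^{15}/n)^s$.
\end{lemma}

\begin{proof}
If $s=0$, then \eqref{eq:beta} leaves only $\tau=0$. Let $s\ge1$, and fix the number $\beta\le\min(3s,D)$ of chains. There are $\beta-s$ junctions outside $U$, which can be chosen in at most $n^{\beta-s}$ ways. For each chain we choose its two ends, its length and its two values, in at most $(D+4)^2D(D+1)^2$ ways. By \eqref{eq:path}, the sum of \eqref{eq:chain} over the interior vertices of the chain is at most $C/n$. The total for this $\beta$ is at most
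\[
 n^{\beta-s}(CD^5/n)^\beta\le(CD^5)^{3s}n^{-s}.
\]
There are at most $3s\le3^s$ values of $\beta$.
\end{proof}

\begin{lemma}\label{lem:moment}
For each $K$ there is $C_K$ with the following property. Let $|U|\le4$, $0\le s\le4$ and $2\le D\le n^{1/C_K}$. Let $\Phi$ be $(U,K)$-tame and homogeneous of degree $k\le D$, and suppose that all its monomials have $\chi\ge s$. Then
\[
 |\E[\Phi(x)]|\le D^{C_K}n^{-s}\theta^k .
\]
\end{lemma}

\begin{proof}
We must bound the sum of $\Omega_U(\tau)^K\theta^{-|\tau|}\E|x^\tau|$ over the doubled $U$-admissible diagrams with $|\tau|\le D$ and $\chi(\tau)\ge s$. Replace $2+|\tau|$ by $2+D$ in $\Omega_U$. The summand then factorises over the free cycles and the rest of the diagram. Free cycles do not affect $\chi$ or $\beta$. By \eqref{eq:beta} and Lemma \ref{lem:count}, the rest of the diagram contributes at most
\[
 \sum_{s'\ge s}(2+D)^{K(1+3s')}\Big(\frac{CD^{15}}n\Big)^{s'}\le D^{C'}n^{-s},
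\]
where $C'$ depends on $K$, provided that $C_K$ is large enough.

By \eqref{eq:path}, the sum of \eqref{eq:chain} over all cycles of length $\ell$ is at most $C/\ell$. A total multiplicity $t$ can be split between the two directions in $t+1$ ways. So the sum over a single free cycle is at most
\[
 \sum_{\ell=3}^D\frac C\ell\sum_{t\ge2}(1+t)^{K+1}(\eta/\theta)^{\ell(t-2)}\le C''\log D,
\]
where $C''$ depends on $K$. The sum over unordered families of free cycles is at most the exponential of this, which is $D^{C''}$.
\end{proof}

\subsubsection*{Inverting the determinant}

\begin{proof}[Proof of Proposition \ref{prop:saw}]
We apply Lemma \ref{lem:moment}, with $D=2L$, to products of two homogeneous parts of degree $k\le L$. All the series below are tame with an absolute constant $K$, by Lemmas \ref{lem:product} and \ref{lem:tame}. So the lemma applies when $\delta$ is small. Bounds on second moments give bounds of type $\prec$ by Markov's inequality, since
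\[
 \|\Phi\|^2\le(L+1)\sum_{k\le L}\theta^{-2k}\Phi_k(x)^2 .
\]

\emph{Step 1: the inverse of $Z$.} Lemma \ref{lem:moment} with $s=0$, applied to $Y_k^2$, gives $\|Y\|\prec1$.

Now set to zero all indeterminates outside a given family of vertex-disjoint cycles $\gamma$. Then $Z=\prod_\gamma(1-a_\gamma)(1-a'_\gamma)$, where $a_\gamma,a'_\gamma$ are the products of $y$ along the two orientations of $\gamma$. By its definition, $Y$ is then the reciprocal of this product. So no monomial of $ZY-1$ is supported on disjoint cycles. Each of its monomials therefore has a vertex of degree at least three.

The same is then true of $(ZY-1)_k^2$, whose monomials thus have $\chi\ge1$ by \eqref{eq:beta}. Lemma \ref{lem:moment} gives $\|ZY-1\|\prec n^{-1/2}$. Hence w.h.p.\ $\|(ZY)^{-1}\|\le2$, and
\begin{equation}\label{eq:Zinv}
 \|Z^{-1}\|\le\|Y\|\,\|(ZY)^{-1}\|\prec1 .
\end{equation}

\emph{Step 2: closed walks.} The series $Z(T-T^\circ)=ZT-ZT^\circ$ is tame. The support of a walk counted by $T-T^\circ$ is connected, has minimum degree at least two, and is not a cycle. So it has a vertex of degree at least three, and so does every monomial of $Z(T-T^\circ)$. As in Step 1, $\|Z(T-T^\circ)\|\prec n^{-1/2}$. With \eqref{eq:Zinv}, this proves the third estimate.

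\emph{Step 3: open walks.} The series $\Delta_{ij}=ZR_{ij}-ZS_{ij}$ is tame with respect to $\{i,j\}$. A non-backtracking walk that is not self-avoiding has a cycle in its support. Every component of a monomial of $Z$ also contains a cycle. So for each monomial of $\Delta_{ij}=Z(R_{ij}-S_{ij})$, the support contains $i$ and $j$, and each of its components contains a cycle.

Let $U=\{i,j,i',j'\}$. It follows that the support of each monomial of $(\Delta_{ij})_k(\Delta_{i'j'})_k$ contains $U$ and has at least as many edges as vertices. Thus $\chi\ge|U|$, and Lemma \ref{lem:moment} gives
\[
 \big|\E[(\Delta_{ij})_k(x)\,(\Delta_{i'j'})_k(x)]\big|\le L^C\theta^{2k}\,n^{-|\{i,j,i',j'\}|}.
\]
The sum of $n^{-|\{i,j,i',j'\}|}$ over all quadruples is bounded. Summing over $(i',j')=(i,j)$ gives $\|\Delta\|_{\HS}\prec1$. Summing over $i,i'$ of one type and $j,j'$ of one type gives $\|V^{\mathsf T}\Delta V\|\prec1$. Since $R-S=Z^{-1}\Delta$, the first two estimates follow from \eqref{eq:Zinv}.
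\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} D. Banerjee. Contiguity and non-reconstruction results for planted partition models: the dense case. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{BR} F. Benaych-Georges and J. Rochet. Outliers in the single ring theorem. \emph{Probab. Theory Related Fields} 165, 2016.

\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182, 2022.

\bibitem{BCN} C. Bordenave, S. Coste and R. R. Nadakuditi. Detection thresholds in very sparse matrix completion. \emph{Found. Comput. Math.} 23, 2023.

\bibitem{BLM} C. Bordenave, M. Lelarge and L. Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. \emph{Ann. Probab.} 46, 2018.

\bibitem{CCH} A. Chakrabarty, S. Chakraborty and R. S. Hazra. Eigenvalues outside the bulk of inhomogeneous Erd\H{o}s--R\'enyi random graphs. \emph{J. Stat. Phys.} 181, 2020.

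\bibitem{Cos} S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{DH} C. B. C. Dean and E. Horton. Functional central limit theorems for non-local branching Markov processes. arXiv preprint, 2025.

\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin. Spectral statistics of Erd\H{o}s--R\'enyi graphs I: local semicircle law. \emph{Ann. Probab.} 41, 2013.

\bibitem{FK} Z. F\"uredi and J. Koml\'os. The eigenvalues of random symmetric matrices. \emph{Combinatorica} 1, 1981.

\bibitem{HS} S. B. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. \emph{Proc. FOCS}, 2017.

\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv preprint, 2024.

\bibitem{HY} J. Huang and H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.} 77, 2024.

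\bibitem{Jan94} S. Janson. Orthogonal decompositions and functional limit theorems for random graph statistics. \emph{Mem. Amer. Math. Soc.} 111, 1994.

\bibitem{Jan04} S. Janson. Functional limit theorems for multitype branching processes and generalized P\'olya urns. \emph{Stochastic Process. Appl.} 110, 2004.

\bibitem{KS} H. Kesten and B. P. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} 37, 1966.

\bibitem{Krz} F. Krzakala, C. Moore, E. Mossel, J. Neeman, A. Sly, L. Zdeborov\'a and P. Zhang. Spectral redemption in clustering sparse networks. \emph{Proc. Natl. Acad. Sci. USA} 110, 2013.

\bibitem{McK} T. McKenzie. An Alon--Boppana bound for the non-backtracking operator. Preprint (cited from memory; details not verified).

\bibitem{MBO} J. Moro, J. V. Burke and M. L. Overton. On the Lidskii--Vishik--Lyusternik perturbation theory for eigenvalues of matrices with arbitrary Jordan structure. \emph{SIAM J. Matrix Anal. Appl.} 18, 1997.

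\bibitem{MNS1} E. Mossel, J. Neeman and A. Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{MNS2} E. Mossel, J. Neeman and A. Sly. A proof of the block model threshold conjecture. \emph{Combinatorica} 38, 2018.

\bibitem{SM} L. Stephan and L. Massouli\'e. Non-backtracking spectra of weighted inhomogeneous random graphs. \emph{Math. Stat. Learn.} 5, 2022.

\bibitem{WF} Y. Watanabe and K. Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. \emph{Advances in Neural Information Processing Systems} 22, 2009.

\end{thebibliography}

\end{document}
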